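\documentclass[10pt,twoside]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks=true]{hyperref}
\newcommand{\R}{\mathbb R}
\newcommand{\n}{\nabla}
\newcommand{\OO}{\Omega}
\newcommand{\curl}{\operatorname{curl}}
\newtheorem{tho}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{coro}{Corollary}
\newtheorem{prop}{Proposition}
\title{\Large\bf On the $L^\infty$ estimates of the gradient of large\\
non-decaying solutions to the Navier--Stokes equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\noindent{\bf Abstract} - {\small A Stokes flow in the plane that is bounded by $U$ has
gradient at most $cUt^{-1/2}$. We prove that, up to a logarithm of the Reynolds number,
the same is true of two-dimensional Navier--Stokes flows of any size: the vorticity is at
most $2Ut^{-1/2}\log^{1/2}(e+U^2t)$. An interior version holds in every plane domain and
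gives Prandtl's scaling as a pointwise upper bound. The powers are sharp, and so is the
logarithm in the class of drift-diffusion equations. We also extend the Liouville theorem
of Koch, Nadirashvili, Seregin and \v Sver\'ak to ancient solutions of growth
$o(|x|^{1/3}+|t|^{1/2})$, with no assumption on the vorticity, and we obtain similar results
for three-dimensional axially symmetric flows without swirl.}
\vskip0.2cm
\noindent{\small Keywords: Navier--Stokes equations, non-decaying solutions, gradient
estimates, Liouville theorems, entropy.}\par
\noindent{\small AMS Subject Classifications: 35B45, 35B53, 35Q30, 76D05.}

\section{Introduction}\label{intro}
Let $\OO\subseteq\R^n$ be an open set. We study the Navier--Stokes equations
\begin{equation}\label{NS}
v_t-\Delta v+v\cdot\n v=-\n\pi_v,\quad \n\cdot v=0\quad\mbox{in }\OO\times(0,T).
\end{equation}
Except in Theorem~\ref{TA}, $n=2$ and $\omega:=\curl v=\partial_1v_2-\partial_2v_1$. By a
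\emph{solution} we mean a locally bounded solenoidal field that satisfies \eqref{NS} when
tested with smooth, compactly supported, solenoidal fields. Nothing is required of the
pressure or of the boundary values.

If the convective term is dropped and $\OO=\R^n$, then
\begin{equation}\label{ST}
\|\n v(t)\|_\infty\le c\,U\,t^{-\frac12},\qquad U:=\sup_{0<s<t}\|v(s)\|_\infty .
\end{equation}
Estimates of this kind for the Stokes problem in bounded and exterior domains are reviewed
and extended by Maremonti in \cite{M}, with a view to Navier--Stokes flows that do not decay
at infinity. For \eqref{NS}, the perturbation of the linear theory gives
\begin{equation}\label{PT}
\|\n v(t)\|_\infty\le c\,U\,t^{-\frac12}\,(1+U^2t)^{\frac12}.
\end{equation}
Here $U^2t$ is the Reynolds number based on the distance travelled by the fluid. Once it
exceeds one, \eqref{PT} gives no further smoothing. The aim of this paper is to show that in
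two dimensions the factor $1+U^2t$ can be replaced by its logarithm.

We recall what is known. Bounded data generate global solutions in the plane \cite{GMS}, and
their velocity grows at most linearly in time \cite{Z,Ga}; for exterior domains see
\cite{A,MS}. The $L^p$-$L^q$ estimates from $\omega(0)$ to $\omega(t)$ hold as for the heat
equation \cite{CL}, but for non-decaying data they reduce to the maximum principle. Gallay
and Slijep\v cevi\'c \cite{GS} proved that a solution which stays bounded is locally close to
the constants for most times. Koch, Nadirashvili, Seregin and \v Sver\'ak \cite{KNSS} proved
that bounded ancient solutions in the plane, and bounded ancient axially symmetric solutions
without swirl, do not depend on $x$. By compactness, this gives
$\|\omega(t)\|_\infty\to0$ for a solution that stays bounded, but with no rate. Lei, Zhang
and Zhao \cite{LZZ} allow the velocity to grow, provided that the vorticity vanishes at
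infinity. Without such a condition we know of results only for steady flows, which are
constant if $v=O(|x|^\alpha)$ with $\alpha<\frac17$ \cite{FZ} or $\alpha<\frac13$ \cite{BFZ};
see \cite{SZ} for a recent account. In bounded domains, Kukavica \cite{Ku} obtained interior
gradient bounds that are polynomial in the data.

We prove the following results.

\begin{tho}\label{TP}
Let $v\in L^\infty(\R^2\times(0,T))$ be a solution and set $U(s):=\|v(s)\|_\infty$. Then, for
$0<\sigma<t<T$,
\begin{equation}\label{TP1}
\|\omega(t)\|_\infty^2\int_0^{t-\sigma}\frac{ds}{U(s)^2}\le
2\log\frac{2\sqrt t+\int_0^tU(s)\,ds}{2\sqrt\sigma}.
\end{equation}
In particular, if $|v|\le U$ in $\R^2\times(0,t)$, then
\begin{equation}\label{TP2}
\|\omega(t)\|_\infty\le2\,U\,t^{-\frac12}\log^{\frac12}(e+U^2t).
\end{equation}
If $v$ is a solution that is bounded in $\R^2\times(0,T)$ for every $T$, then
\begin{equation}\label{TP3}
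\limsup_{t\to\infty}\|\omega(t)\|_\infty\le\sqrt2\,\limsup_{t\to\infty}t^{-\frac12}\|v(t)\|_\infty .
\end{equation}
\end{tho}

\begin{tho}\label{TI}
Let $\OO\subseteq\R^2$ be any open set and let $v$ be a solution with $|v|\le U$ in
$\OO\times(0,T)$. Set $d:=\operatorname{dist}(x,\partial\OO)\in(0,\infty]$ and
$\tau:=\min\{t,\,d^2,\,d/U\}$. Then, with an absolute constant $c$, almost everywhere in
$\OO\times(0,T)$,
\begin{equation}\label{TI1}
\begin{aligned}
|\omega(x,t)|&\le c\,U\tau^{-\frac12}\log^{\frac12}(e+U^2\tau),\\
|\n v(x,t)|&\le c\,U\tau^{-\frac12}\log^{\frac32}(e+U^2\tau).
\end{aligned}
\end{equation}
\end{tho}

\begin{tho}\label{TL}
Let $v$ be a solution in $\R^2\times(-\infty,0)$. Assume that for every $A>0$ there is $C_A$
such that
\begin{equation}\label{TL1}
|v(x,t)|\le A\big(|x|^{\frac13}+|t|^{\frac12}\big)+C_A .
\end{equation}
Then $v$ does not depend on $x$.
\end{tho}

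In three dimensions we use cylindrical coordinates $(r,z)$, consider fields
$v=v_r(r,z,t)e_r+v_z(r,z,t)e_z$, and set $\eta:=(\partial_zv_r-\partial_rv_z)/r$.

\begin{tho}\label{TA}
Let $n=3$ and let $v$ be an axially symmetric solution without swirl. If $|v|\le U$ in
$\{|x|<U\tau\}\times(t-\tau,t)$ and $U^2\tau\ge16$, then
\begin{equation}\label{TA1}
|\eta(x,t)|\le c\,U^{\frac32}\tau^{-\frac34}\log^{\frac34}(U^2\tau)\quad\mbox{for }|x|\le U\tau/8 .
\end{equation}
Consequently, such a solution in $\R^3\times(-\infty,0)$ does not depend on $x$ if
$|v|\le C(1+|x|^\alpha+|t|^\beta)$ with $0\le\alpha<\frac13$ and $0\le\beta<\frac12$.
\end{tho}

The proof of Theorem~\ref{TP} uses only two facts: $\omega$ solves
\begin{equation}\label{DD}
\theta_t+a\cdot\n\theta=\Delta\theta
\end{equation}
with a bounded solenoidal drift $a$, and $\omega$ is the curl of a bounded field. The next
result states in which sense the estimates are sharp.

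\begin{prop}\label{PS}
There is an absolute constant $c_0>0$ with the following properties.
\begin{itemize}
\item[i.] For every $t\ge1$ there is a solution in $\R^2\times(0,\infty)$ with $|v|\le1$ and
$|\omega(0,t)|\ge c_0t^{-\frac12}$. For every $d\ge1$ there is a steady solution in
$\{|x|<d\}$ with $|v|\le4$ and $|\omega(0)|\ge c_0d^{-\frac12}$.
\item[ii.] For every $T\ge1$ there are $U\ge1$, a smooth solenoidal field $a=a(x)$ and a
bounded solution $\theta=\curl w$ of \eqref{DD} in $\R^2\times(0,\infty)$ such that
$|a|\le U$, $|w|\le U$ and
\[
\theta(0,T)\ge c_0\,U\,T^{-\frac12}\log^{\frac12}(e+U^2T).
\]
\end{itemize}
\end{prop}

As in \cite{M}, the starting point is a Green identity with the adjoint problem, here the
adjoint of the vorticity equation. Its solution $\rho(s)$ is a probability density. The
identity bounds $|\omega(x,t)|$ by $\|v(t-s)\|_\infty\|\n\rho(s)\|_1$ for every $s$. We have
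no good estimate of $\|\n\rho(s)\|_1$ at a given time. However, its square is dominated by
the rate at which $\rho$ produces entropy. A solenoidal drift produces none, and the total
entropy is at most the logarithm of the area that $\rho$ can reach. Thus the size of the
drift enters only through a logarithm.

The comparison of entropy and moments goes back to Nash \cite{N}. That slow growth of the
entropy forces a Liouville property is a known principle for random walks \cite{KV,BDKY}, and
the entropy balance of a positive vorticity is used in \cite{FHM}. What we add is the pairing
of the adjoint density with the relation $\omega=\curl v$.

With viscosity $\nu$, and for $t\ge d/U\ge\nu/U^2$, the first estimate in \eqref{TI1} reads
\[
|\omega|\le c\,\frac Ud\,\big(Re\,\log(e+Re)\big)^{\frac12},\qquad Re:=\frac{Ud}\nu ,
\]
while local regularity theory gives $c\,(U/d)\,Re$. So, up to the logarithm, a bounded plane
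flow has no shear layer of strength $U$ thinner than Prandtl's $d\,Re^{-1/2}$ at distance $d$
from the walls. This applies in particular to the solutions of \cite{A,MS} in exterior
domains. The results have definite limits. They bound the gradient in terms of the velocity,
and do not bound the velocity in terms of the data. They give nothing new on $\partial\OO$.
We do not know whether the logarithm is needed for \eqref{NS} itself, or whether the
exponents in \eqref{TL1} are the best possible.

The paper is organized as follows. Section~\ref{NPR} contains notation and known estimates.
In Section~\ref{AP} we study the adjoint problem, and in Section~\ref{CQ} we localize the Green
identity. The four theorems and Proposition~\ref{PS} are proved in Section~\ref{PR}.

\section{Some notation and preliminary results}\label{NPR}
We write $B_R$ for the ball of radius $R$ centered at the origin and
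$\n^\perp:=(-\partial_2,\partial_1)$. In the plane $\omega=\n^\perp\cdot v$ and
$\Delta v=\n^\perp\omega$. Equations \eqref{NS} are invariant under translations and under
$v\mapsto\ell\,v(\ell x,\ell^2t)$. The quantity $U^2\tau$ is invariant under this scaling.

The first lemma is a quantitative form of Serrin's interior regularity \cite{Se}; compare
\cite[Section 4]{KNSS}.

\begin{lemma}\label{LR}
Let $n=2,3$, and let $v$ be a solution with $|v|\le U$ in $B_\ell\times(-\ell^2,0)$, where
$U\ell\le1$. Then $|\n^kv|\le c_kU\ell^{-k}$ a.e.\ in $B_{\ell/2}\times(-\ell^2/2,0)$ for
every $k$. In this set $\curl v$ and its space derivatives are Lipschitz continuous, and the
vorticity equation holds a.e.
\end{lemma}
\begin{proof}
We may take $\ell=1$, so that $U\le1$. In the sense of distributions,
\[
(\partial_t-\Delta)\curl v=-\curl\n\cdot(v\otimes v),\qquad \Delta v=-\curl\curl v .
\]
Extend $v\otimes v$ by zero. By the parabolic Calder\'on--Zygmund estimate, the heat potential
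of the first right hand side has $L^q$ norm at most $c_qU^2$, for all $q\in(1,\infty)$. Its
difference with $\curl v$ is caloric and of size $c_qU$ in $L^q_tW^{-1,q}_x$. Hence $\curl v$,
and then $\n v$, are of size $c_qU$ in $L^q$ on a smaller cylinder. We differentiate in $x$
and repeat the argument. This gives the same bound for all $\n^kv$, and so for all
$\partial_t\n^k\curl v$. Sobolev's embedding bounds $\n^k\curl v$ pointwise, and the two
equations give the remaining claims.
\end{proof}

We always use the continuous representative of the vorticity. If $\Delta v=\n^\perp\omega$ in
$B_R\subset\R^2$ and $0<\delta<R$, the usual splitting of the Biot--Savart integral at
$|y|=\delta$ gives
\begin{equation}\label{BS}
|\n v(0)|\le c\Big(R^{-1}\sup_{B_R}|v|+\log\frac{eR}\delta\,\sup_{B_R}|\omega|
+\delta\sup_{B_R}|\n\omega|\Big).
\end{equation}

We call $\rho$ an \emph{admissible density} on $\R^N$ if $\rho$ is smooth and positive,
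$\int\rho=1$, and $\rho$ and its derivatives decay faster than every exponential. Its entropy,
Fisher information and second moment are
\[
H:=-\int\rho\log\rho,\qquad I:=\int\frac{|\n\rho|^2}\rho,\qquad M:=\int|y|^2\rho .
\]
They are finite. For $I$ this follows from the inequality
$|\n\rho(y)|^2\le c\rho(y)\sup_{y+B_1}(\rho+|D^2\rho|)$, valid for nonnegative functions. For
$N=2$ we shall use
\begin{equation}\label{EN}
e^H\le\pi e\,M,\qquad e^H\,I\ge4\pi e .
\end{equation}
The first inequality says that Gaussians maximize the entropy. The second is Stam's
inequality \cite{St}; for the form in several variables see \cite{DCT}.

\section{The adjoint problem}\label{AP}
Let $b$ be a field on $\R^N\times(0,S)$, bounded together with all its space derivatives, and
let $\rho_0$ be an admissible density. We consider
\begin{equation}\label{AD}
\rho_s=\Delta\rho+\n\cdot(b\rho)\ \mbox{ in }\R^N\times(0,S),\qquad \rho(0)=\rho_0 .
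\end{equation}
By weighted energy estimates and the strong maximum principle, the solution is an admissible
density for each $s\in[0,S]$, with decay uniform in $s$. If $f$ and its derivatives grow at
most exponentially, then
\begin{equation}\label{GI}
\frac d{ds}\int\rho f=\int\rho\,(f_s+\Delta f-b\cdot\n f).
\end{equation}
We denote by $H(s)$, $I(s)$, $M(s)$ the quantities associated with $\rho(s)$.

\begin{lemma}\label{LE}
The functions $H$ and $M$ are Lipschitz continuous and, for a.e.\ $s$,
\begin{equation}\label{LE1}
H'=I-\int\rho\,\n\cdot b,\qquad M'\le2N+2M^{\frac12}\Big(\int|b|^2\rho\Big)^{\frac12}.
\end{equation}
\end{lemma}
\begin{proof}
The second relation follows from \eqref{GI} with $f=|y|^2$. For the first, set
$h_\delta(\rho):=\rho\log(\rho+\delta)$. Then
\[
\frac d{ds}\int h_\delta(\rho)=-\int h_\delta''(\rho)\big(|\n\rho|^2+\rho\,b\cdot\n\rho\big).
\]
We have $0<h''_\delta(\rho)\le2/\rho$, and $h''_\delta(\rho)\to1/\rho$ as $\delta\to0$. We
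integrate in $s$ and conclude by dominated convergence.
\end{proof}

\section{Some consequences of the results of Section~\ref{AP}}\label{CQ}
Let $\chi\in C^\infty_0(\R^N)$. Suppose that $\theta$ solves \eqref{DD} near
$\operatorname{supp}\chi$ for $-S\le t\le0$, and that $b(y,s)=a(y,-s)$ there. Set
\[
m(s):=\int\rho(y,s)\,\chi(y)\,\theta(y,-s)\,dy .
\]
From \eqref{GI} we obtain the Green identity
\begin{equation}\label{GL}
m'(s)=\int\rho\,\big(2\n\chi\cdot\n\theta+\theta\Delta\chi-\theta\,b\cdot\n\chi\big).
\end{equation}
If $\theta$ is a solution in all of $\R^N$ with bounded derivatives, we may take
$\chi\equiv1$, and then $m$ is constant.

\begin{lemma}\label{LF}
Let $N=2$ and $\theta=\curl v$. Then, for a.e.\ $s$,
\begin{equation}\label{LF1}
|m(s)|\le\Big(\int_{\operatorname{supp}\chi}|v(y,-s)|^2\rho(y,s)\,dy\Big)^{\frac12}
\Big(\|\chi\|_\infty I(s)^{\frac12}+\|\n\chi\|_\infty\Big).
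\end{equation}
\end{lemma}
\begin{proof}
An integration by parts gives
$m=-\int\rho\,v\cdot(\chi\n^\perp\log\rho+\n^\perp\chi)$. We apply the Schwarz inequality with
respect to the measure $\rho\,dy$.
\end{proof}

For $\tau\ge16$ we fix radial functions $\chi_\tau$, $\widetilde\chi_\tau$ with values in
$[0,1]$ and with $k$-th derivatives bounded by $c_k\tau^{-k}$. The first equals $1$ on
$B_{\tau/4}$ and is supported in $B_{\tau/2}$. The second equals $1$ on $B_{\tau/2}$ and is
supported in $B_{3\tau/4}$.

\begin{lemma}\label{LL}
Let $\tau\ge16$, $D\ge1$, $S:=\tau/(16(N+1+D))$ and $\chi=\chi_\tau$. Assume that $|b|\le D$,
that $|\theta|+|\n\theta|\le D$ in $B_{\tau/2}\times[-S,0]$, and that
$\int e^{|y|}\rho_0\le De^{\tau/8}$. Then, for $s\in[0,S]$,
\begin{equation}\label{LL1}
|m(s)-m(0)|\le c\,\tau^{-1},\qquad M(s)\le c\,\tau^2,
\end{equation}
where $c$ depends only on $N$ and $D$.
\end{lemma}
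\begin{proof}
The function $f:=\exp\sqrt{1+|y|^2}$ satisfies $\Delta f-b\cdot\n f\le(N+1+D)f$. By
\eqref{GI}, $\int e^{|y|}\rho(s)\le c\,e^{3\tau/16}$. Splitting the integral at $|y|=\tau$, we
get the bound for $M$. Moreover, the mass of $\rho(s)$ outside $B_{\tau/4}$ is at most
$c\,e^{-\tau/16}$. Hence \eqref{GL} gives $|m'|\le c\,e^{-\tau/16}$.
\end{proof}

\section{Proof of Theorems \ref{TP}--\ref{TA} and of Proposition \ref{PS}}\label{PR}

\subsection{\it Proof of Theorem \ref{TP}.}
By translation it suffices to estimate $\omega(0,t)$. Fix $S\in(\sigma,t)$. By
Lemma~\ref{LR}, the field $b(y,s):=v(y,t-s)$ has bounded space derivatives for $0<s<S$. Let
$\rho$ solve \eqref{AD} with $\rho_0=(4\pi\varepsilon)^{-1}e^{-|y|^2/4\varepsilon}$. We apply
Section~\ref{CQ} with $\chi\equiv1$ and with the origin of time placed at $t$. Then
$m=\int\rho_0\,\omega(t)$ is constant. Since $\n\cdot b=0$, Lemmas \ref{LE} and \ref{LF} give
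\begin{equation}\label{P1}
m^2\int_\sigma^S\frac{ds}{U(t-s)^2}\le\int_\sigma^SI\,ds=H(S)-H(\sigma).
\end{equation}
By \eqref{EN}, $(e^H)'=e^HI\ge4\pi e$, so $e^{H(\sigma)}\ge4\pi e\,\sigma$. By \eqref{LE1},
$M'\le4+2U(t-s)M^{1/2}$ with $M(0)=4\varepsilon$. The function
$\big(2\sqrt{s+\varepsilon}+\int_0^sU(t-s')ds'\big)^2$ satisfies the opposite inequality and
has the same initial value, so it dominates $M$. Using \eqref{EN} again, we get
\[
H(S)-H(\sigma)\le\log\frac{M(S)}{4\sigma}\le
2\log\frac{2\sqrt{t+\varepsilon}+\int_0^tU}{2\sqrt\sigma}.
\]
We insert this in \eqref{P1}, let $\varepsilon\to0$ and $S\to t$, and obtain \eqref{TP1}.

If $|v|\le U$, the choice $\sigma=t/4$ gives
\[
\frac{3t}{4U^2}\,\|\omega(t)\|_\infty^2\le\log(2+U\sqrt t)^2\le\log(5+5U^2t)\le2\log(e+U^2t),
\]
which implies \eqref{TP2}. Finally, suppose that $U(s)\le A\sqrt s$ for large $s$, and take
$\sigma=t/2$. As $t\to\infty$, the integral on the left of \eqref{TP1} is at least
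$A^{-2}\log t-O(1)$, and the right hand side is at most $2\log t+O(1)$. This proves
\eqref{TP3}. \hfill$\Box$

\subsection{\it Proof of Theorem \ref{TI}.}
If $U^2\tau\le16$, we apply Lemma~\ref{LR} with $\ell=\sqrt\tau/4$. Otherwise we rescale and
translate so that $U=1$, $\tau>16$, the point under consideration is $(0,0)$, and $|v|\le1$ in
$B_\tau\times(-\tau,0)$. By Lemma~\ref{LR} with $\ell=1$,
\begin{equation}\label{I1}
|\n^kv|\le c_k\quad\mbox{in }B_{3\tau/4}\times(-\tau/2,0).
\end{equation}
Write $v=\n^\perp\psi$ in $B_\tau$ with $\psi(0,\cdot)=0$, so that $|\psi|\le\tau$, and set
\[
b(y,s):=\n^\perp(\widetilde\chi_\tau\psi)(y,-s).
\]
This field is solenoidal, is bounded by an absolute constant, and equals $v(y,-s)$ in
$B_{\tau/2}$. Let $\rho$ solve \eqref{AD} with
$\rho_0=\pi^{-1}\tau^2e^{-\tau^2|y|^2}$. Lemma~\ref{LL} applies to $\theta=\omega$ with an
absolute constant $D$. In particular $S$ is a fixed fraction of $\tau$.

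By \eqref{I1}, $|m(0)-\omega(0,0)|\le c/\tau$. Hence \eqref{LL1} and \eqref{LF1} give
\[
|\omega(0,0)|\le I(s)^{\frac12}+c/\tau\quad\mbox{for a.e. }s\in(0,S).
\]
On the other hand $H(0)\ge-\log\|\rho_0\|_\infty\ge-2\log\tau$, and $H(S)\le c\log\tau$ by
\eqref{EN} and \eqref{LL1}. By Lemma~\ref{LE}, $\int_0^SI\le c\log\tau$. Averaging in $s$, we
find $|\omega(0,0)|\le c\,(\tau^{-1}\log\tau)^{1/2}$. This is the first estimate in
\eqref{TI1}.

At the points of $B_{\sqrt\tau}$ the value of $\tau$ is at least half its value at the origin.
So the same bound for $\omega$ holds in this ball, with a larger $c$. The second estimate
follows from \eqref{I1} and from \eqref{BS} with $R=\sqrt\tau$ and $\delta=1/\tau$.
\hfill$\Box$

\subsection{\it Proof of Theorem \ref{TL}.}
Theorem~\ref{TI} would lose a logarithm here. We avoid the loss by using the entropy produced
at all time scales together.

Condition \eqref{TL1} is preserved when the origin is moved to any point of
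$\R^2\times(-\infty,0)$. So we may assume that $v$ is defined slightly beyond $t=0$, and prove
that $\omega(0,0)=0$. By Lemma~\ref{LR}, $\omega$ and $\n\omega$ grow at most polynomially in
$\R^2\times(-\infty,0]$. Fix a centered Gaussian density $\rho_0$ and set
$m_0:=\int\rho_0\,\omega(\cdot,0)$. Below, $C$ denotes constants that may depend on $v$ and
$\rho_0$, but not on $A$, $R$ or $S$.

Let $\zeta\in C_0^\infty(B_2)$, with $0\le\zeta\le1$ and $\zeta=1$ on $B_1$. Write
$v=\n^\perp\psi$ with $\psi(0,\cdot)=0$, and for $R\ge1$ set
\[
b(y,s):=\n^\perp\big(\zeta(y/2R)\,\psi(y,-s)\big),\qquad \chi(y):=\zeta(y/R).
\]
Then $b$ is solenoidal and equals $v(y,-s)$ in $B_{2R}$. Since
$|\psi(y,t)|\le|y|\sup_{B_{|y|}}|v(\cdot,t)|$, condition \eqref{TL1} with $A=1$ gives
\begin{equation}\label{L1}
|b(y,s)|\le C\big(|y|^{\frac13}+(1+s)^{\frac12}\big).
\end{equation}
Let $\rho$ solve \eqref{AD}. By \eqref{L1} and \eqref{GI} with $f=(1+|y|^2)^k$, every moment
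of $\rho$ is bounded on bounded time intervals, uniformly in $R$. The integrand in \eqref{GL}
is supported in $|y|\ge R$ and is at most $\rho$ times a fixed polynomial. Therefore, for each
$S$,
\begin{equation}\label{L2}
m(s)\to m_0\ \mbox{ as }R\to\infty,\mbox{ uniformly in }s\in[0,S].
\end{equation}
By \eqref{LE1}, \eqref{L1} and Jensen's inequality, $Z:=M+(1+s)^3$ satisfies
$Z'\le CZ^{2/3}$. Hence $M(s)\le C(1+s)^3$. This has two consequences. By \eqref{EN} and
Lemma~\ref{LE},
\[
\int_0^SI\,ds=H(S)-H(0)\le C\log S\quad\mbox{for }S\ge2 .
\]
By \eqref{TL1} and Jensen's inequality, for every $A>0$ there is $s_A\ge2$, independent of
$R$, such that
\[
\int|v(y,-s)|^2\rho(y,s)\,dy\le CA^2s\quad\mbox{for }s\ge s_A .
\]
Lemma~\ref{LF} now gives
\[
\int_{s_A}^S\frac{m(s)^2}s\,ds\le CA^2\int_0^S(I+R^{-2})\,ds\le CA^2(\log S+SR^{-2}).
\]
We let $R\to\infty$ and use \eqref{L2}. Then we divide by $\log S$ and let $S\to\infty$. The
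result is $m_0^2\le CA^2$ for every $A>0$, that is $m_0=0$. As $\rho_0$ is an arbitrary
centered Gaussian, $\omega(0,0)=0$.

Thus $\omega\equiv0$. For a.e.\ $t$ the field $v(\cdot,t)$ is harmonic and grows sublinearly,
so it is constant. \hfill$\Box$

\subsection{\it Proof of Theorem \ref{TA}.}
We may assume that $U=1$, $t=0$ and $\tau\ge16$. Then \eqref{I1} holds. Let
$\psi:=\int_0^rv_z\,r'dr'$ and $\widetilde\psi:=\widetilde\chi_\tau\psi$, so that
$|\widetilde\psi|\le r^2/2$, and set
\[
b_r(r,z,s):=-r^{-1}\partial_z\widetilde\psi(r,z,-s),\qquad
b_z(r,z,s):=r^{-1}\partial_r\widetilde\psi(r,z,-s).
\]
These functions are bounded by an absolute constant, and in $B_{\tau/2}$ they equal $v_r$ and
$v_z$ at time $-s$.

As in \cite{KNSS}, we regard $r$ as $|y'|$, where $y=(y',z)\in\R^4\times\R$. The functions
$\eta$, $b_r/r$ and $b_z$ are smooth and even in $r$, so they are smooth in $y$. By \eqref{I1},
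$|\eta|+|\n\eta|\le c$ in $B_{\tau/2}\times[-\tau/2,0]$. The vorticity equation
\[
\eta_t+v_r\partial_r\eta+v_z\partial_z\eta=\partial_r^2\eta+\frac3r\,\partial_r\eta+\partial_z^2\eta
\]
is \eqref{DD} with $N=5$. The field $b:=(b_r\,y'/r,\,b_z)$ is not solenoidal in $\R^5$. Instead
$\n\cdot b=2b_r/r$.

Let $y_0\in\R^5$ have the same coordinates $(r,z)$ as $x$. Let $\rho_0$ be the average of
$\pi^{-5/2}\tau^5e^{-\tau^2|y-y_0|^2}$ over the rotations of $y'$. The solution $\rho$ of
\eqref{AD} depends only on $(r,z,s)$. By Lemma~\ref{LL} with $\theta=\eta$,
\begin{equation}\label{A1}
|\eta(x,0)|\le|m(s)|+c/\tau,\qquad M(s)\le c\tau^2\qquad\mbox{for }s\in[0,S],
\end{equation}
where $S$ is a fixed fraction of $\tau$. We set
\[
K:=\int\frac\rho{r^2},\qquad L:=\int\rho\log r,\qquad J:=\int\rho\,|\n\log(r^2\rho)|^2 .
\]
Since $dy=2\pi^2r^3\,dr\,dz$, we have
$m=2\pi^2\iint r^2\rho\,\chi_\tau\,(\partial_zv_r-\partial_rv_z)\,dr\,dz$. We integrate by
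parts, with no boundary term at $r=0$, and apply the Schwarz inequality:
\begin{equation}\label{A2}
|m|\le K^{\frac12}\big(J^{\frac12}+c/\tau\big).
\end{equation}

In $\R^5$ we have $\Delta\log r=2/r^2$ in the sense of distributions. Hence $J=I-4K$, and
\eqref{GI}, \eqref{LE1} give
\begin{equation}\label{A3}
L'=2K-\int\rho\,\frac{b_r}r,\qquad H'=I-2\int\rho\,\frac{b_r}r,\qquad (H-2L)'=J .
\end{equation}
Note that $H-2L=-\int\rho\log(r^2\rho)$. The function $r^{-2}(1+|y|^2)^{-2}$ is integrable on
$\R^5$, so Jensen's inequality gives
\[
-\log\|\rho\|_\infty-\log M\le H-2L\le c+2\log(1+M),\qquad
-\tfrac12\log K\le L\le\tfrac12\log M .
\]
We use the lower bounds at $s=0$, where $\|\rho_0\|_\infty\le\tau^5$ and $K(0)\le c\tau^2$,
and the upper bounds at $s=S$. With \eqref{A1} and \eqref{A3} we obtain
\[
\int_0^SJ\,ds\le c\log\tau,\qquad L(S)-L(0)\le c\log\tau .
\]
Moreover,
\[
\Big|\int\rho\,\frac{b_r}r\Big|=\Big|\int\frac{\widetilde\psi}{r^2}\,\partial_z\rho\Big|
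\le\tfrac12J^{\frac12}.
\]
So the first identity in \eqref{A3} yields $\int_0^SK\,ds\le c\,(\tau\log\tau)^{1/2}$. We
average \eqref{A2} over $(0,S)$ and find
\[
\frac1S\int_0^S|m|\,ds\le\frac c\tau\,(\tau\log\tau)^{\frac14}(\log\tau)^{\frac12}
=c\,\Big(\frac{\log\tau}\tau\Big)^{\frac34}.
\]
Together with \eqref{A1}, this proves \eqref{TA1}.

For the last statement choose $\gamma<\frac12$ with $\gamma>\beta$ and
$\gamma>\alpha(1+\gamma)$. This is possible because $\alpha<\frac13$ and $\beta<\frac12$. For
fixed $(x,t)$ and large $\tau$, estimate \eqref{TA1} applies with $U=\tau^\gamma$, and its
right hand side tends to zero. Hence $\curl v\equiv0$, and we conclude as in the proof of
Theorem~\ref{TL}. \hfill$\Box$

\subsection{\it Proof of Proposition \ref{PS}.}
We begin with point i. For the first claim take the shear flow
$v(x,s)=(e^{-k^2s}\sin kx_2,\,0)$ with $k=t^{-1/2}$. For the second take Kovasznay's flow
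\cite{Ko},
\[
v=\Big(1+e^{\lambda x_1}\sin kx_2,\ \frac\lambda k\,e^{\lambda x_1}\cos kx_2\Big),\qquad
k=d^{-\frac12},\quad\lambda^2-\lambda=k^2,\quad\lambda<0 .
\]
It is solenoidal, its vorticity is $\omega=\frac\lambda ke^{\lambda x_1}\cos kx_2$, and
$v\cdot\n\omega=\lambda\omega=\Delta\omega$. Since $k^2/2\le|\lambda|\le k^2\le1$, we have
$|v|\le1+e$ in $B_d$ and $|\omega(0)|\ge k/2$.

We turn to point ii. In the strip $\Sigma:=\{|x_2|<\pi/2\}$ set
\[
V:=\tfrac12\log(1+x_1^2)-5\log\cos x_2,\qquad
a_0:=\n^\perp(4x_1\tan x_2)=4\,(-x_1\sec^2x_2,\ \tan x_2).
\]
The function $V$ is nonnegative, has compact sublevel sets in $\Sigma$, and satisfies
\begin{equation}\label{S1}
\Delta V-a_0\cdot\n V\le1+9\sec^2x_2-20\tan^2x_2\le10 .
\end{equation}
Let $g$ be smooth, with $g=1$ on $(-\infty,0]$ and $g=0$ on $[1,\infty)$. Set
\[
\psi:=4\,g(V-20T)\,x_1\tan x_2,\qquad a:=\n^\perp\psi .
\]
On the support of $\psi$ we have $|x_1|\le e^{20T+1}$ and $\sec x_2\le e^{4T+1}$. Hence
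$|a|\le U:=c_1e^{40T}$, with an absolute constant $c_1\ge1$.

Let $\theta_1$ be the bounded solution of \eqref{DD} in $\Sigma$ with initial value $1$ and
boundary value $0$. Then $0\le\theta_1\le1$. In $\{V<20T\}$ we have $a=a_0$, so by \eqref{S1}
the function $1-(V+10t)/(20T)$ is a subsolution there. It does not exceed $\theta_1$ on the
parabolic boundary. The maximum principle gives $\theta_1(0,T)\ge\frac12$.

We extend $\psi$ and $\theta_1$ to the plane by odd reflections across the lines
$x_2\in\frac\pi2+\pi\mathbb Z$. Then $\theta_1$ solves \eqref{DD} in $\R^2$, and it is
$2\pi$-periodic in $x_2$ with zero mean. So $\theta_1=\curl w_1$, where
$w_1:=\big(-\int_0^{x_2}\theta_1\,dx_2',\,0\big)$ and $|w_1|\le\pi$. We take
$\theta:=U\theta_1/\pi$ and $w:=Uw_1/\pi$. Then $\theta(0,T)\ge U/(2\pi)$, while
$\log(e+U^2T)\le cT$. \hfill$\Box$

\end{document}
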